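\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\bfseries {\large ABSOLUTELY CONTINUOUS SPECTRUM OF NON-LEBESGUE TYPE
IN DYNAMICAL SYSTEMS WITH HIDDEN PERIODICITIES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a mixing automorphism whose maximal spectral type is absolutely
continuous but not equivalent to Lebesgue measure. The same construction
realizes every symmetric Borel subset of the circle as the absolutely
continuous part of a spectrum, and gives a negative answer to Katok's question
on the supports of a spectral sequence.
\end{abstract}

\section{Introduction}

Let $T$ be an ergodic automorphism of a non-atomic standard probability space,
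and let $Uf=f\circ T^{-1}$ be its Koopman operator. Each $f\in L_2$ generates
a stationary sequence, with spectral measure $\sigma_f$ given by
\begin{equation}
\langle U^nf,f\rangle=\int_{\T}e(n\lambda)\,\sigma_f(d\lambda),\quad n\in\Z,
\label{spec}
\end{equation}
where $\T=\mathbb{R}/\Z$ and $e(\lambda)=\exp(2\pi i\lambda)$. Write
$M_\sigma$ for multiplication by $e(\lambda)$ in $L_2(\T,\sigma)$. On the
space $L_2^0$ of functions with zero mean,
\begin{equation}
U\cong M_{\sigma_1}\oplus M_{\sigma_2}\oplus\cdots,\qquad
\sigma_1\gg\sigma_2\gg\cdots . \label{seq}
\end{equation}
The measures $\sigma_j$, unique up to equivalence, form the spectral sequence
of $T$, and the class of $\sigma_1$ is the maximal spectral type. All these
classes are symmetric under $\lambda\mapsto-\lambda$, and the topological
support of $\sigma_1$ is the whole circle (see Katok and Thouvenot, 2006).

We are concerned with two further restrictions that might hold in
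(\ref{seq}). Both are listed as open problems in Section 3 of the survey by
Kanigowski and Lema\'nczyk (2020). The second question is due to Katok, see
Katok and Lema\'nczyk (2009).

\medskip

\textbf{Q1.} If $\sigma_1$ is absolutely continuous (a.c.), must it be
equivalent to Lebesgue measure?

\textbf{Q2.} Must every non-zero measure $\sigma_j$ have full topological
support?

\medskip

In this paper both questions are answered in the negative. For a Borel set
$E\subset\T$, let $|E|$ be its Lebesgue measure, $E^\circ$ its interior, and
$M_E$ the operator $M_\sigma$ with $\sigma=\mathbf{1}_E\,d\lambda$. For
\emph{every} symmetric Borel set $E$ we construct a weakly mixing automorphism
such that, on $L_2^0$,
\begin{equation}
U\cong M_\tau\oplus M_E\oplus M_E\oplus\cdots , \label{main}
\end{equation}
where $\tau$ is singular and $\tau(E^\circ)=0$ (Theorem \ref{thmain}). If
$E^\circ$ contains the rational points, which allows $|E|$ to be arbitrarily
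small, we obtain $\tau=0$. This settles \textbf{Q1} (Theorem \ref{thq1}). If
$E$ is a short arc, we obtain a counterexample to \textbf{Q2} (Theorem
\ref{thq2}).

The construction has a parallel in the work of Ivanov, Leonenko, Ruiz-Medina and
Zhurakovsky (2013) on hidden periodicities in cyclically dependent noise. They
describe a trigonometric regression by measures of Fej\'er type, which tend to
an atomic measure. The estimates behave regularly when the atoms do not
overlap the frequencies at which the spectrum of the noise is concentrated. We
use a similar separation of two spectra as a rule of construction. At each stage,
every function becomes a periodic regression plus a noise. A cyclical
probability law switches the harmonics on outside $E$, where spectral mass has
to be removed. It switches them off on the parts of $E^\circ$ where mass has
already been deposited, so that no singularity builds up there. No limit theorem of that paper is needed.

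To our knowledge, in all earlier examples where a non-zero a.c.\ part of
$\sigma_1$ has been identified, it is equivalent to Lebesgue measure. This is
the case under positive entropy, by Rokhlin and Sinai (1961), and for compact
Abelian extensions of rotations, by the purity law of Helson (1986). For
Gaussian systems it holds because the Hermite expansion produces all the
convolution powers of the spectral measure. Lebesgue spectrum with zero entropy
was obtained by Newton and Parry (1966), and a Lebesgue component of
multiplicity two by Mathew and Nadkarni (1984). De la Rue (1998) showed that
every ergodic automorphism induces one of Lebesgue maximal spectral type. For
flows on surfaces, see Fayad, Forni and Kanigowski (2021). The work on
multiplicities surveyed by Danilenko (2013) concerns the set of values of the
multiplicity function, whereas \textbf{Q2} asks where these values are taken.

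Several ingredients of our construction are known. Random spacers were
introduced by Ornstein (1972), and Bourgain (1993) proved that Ornstein's
rank-one maps almost surely have singular spectrum. We use all the outcomes of
the spacers at once, in different columns. The use of independent delays to
spread out a spectral measure appears in de la Rue (1998), which is the closest
earlier construction. Formula (\ref{rec}) below is a finite version of the
classical splitting of the spectrum of a randomly displaced lattice into Bragg
peaks and a diffuse part, see Hof (1995). Klatt, Kim and Torquato (2020)
studied how zeros of the characteristic function of the displacement hide these
peaks.

Finite Lebesgue multiplicity, and in particular Banach's problem, is outside
the scope of this paper.

\section{Cyclical displacement laws}

A symmetric Borel set $E\subset\T$ is fixed from now on. For each $k\geq1$ we
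need integers $d_k\geq2$, $t_k\geq1$, and a list
$a_k(1),\dots,a_k(d_k)$ of integers in $[0,t_k]$, with repetitions allowed. The
$k$-th displacement law is the law of a uniformly chosen entry of this list.
Put
\begin{equation*}
c_k(\lambda)=\Big|\frac1{d_k}\sum_{u=1}^{d_k}e(a_k(u)\lambda)\Big|^2\in[0,1].
\end{equation*}
We impose three conditions.

\medskip

\textbf{A1.} The series $\sum_kc_k(\lambda)$ converges for almost every
$\lambda\in E$, and diverges for almost every $\lambda\notin E$.

\textbf{A2.} For every compact set $C\subset E^\circ\setminus\{0\}$, we have
$\sum_k\sup_Cc_k<\infty$.

\textbf{A3.} For every $\lambda\neq0$, we have
$\limsup_kc_k(\lambda)\leq1/4$.

\begin{lemma}
\label{lemlaws} There exist displacement laws satisfying
\textbf{A1}--\textbf{A3}.
\end{lemma}

\begin{proof}
Choose symmetric compact sets
$K_1\subset K_2\subset\dots\subset\T\setminus(E\cup\{0\})$ whose union has full
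measure in $\T\setminus E$. Choose symmetric open sets $O_m\supset K_m$, lying
within distance $1/m$ of $K_m$, with $0\notin O_m$ and
$|O_m\setminus K_m|\leq2^{-m}$. If $K_m$ is empty, so is $O_m$. Let
$\psi_m:\T\to[0,1]$ be smooth and even, equal to $1$ on $K_m$ and to $0$
outside $O_m$.

Put $\eta_m=2^{-m-1}$ and $g_m(\lambda)=(1-|\lambda|/\eta_m)_+^2$ for
$|\lambda|\leq1/2$. The Fourier coefficients of $g_m$ are
\begin{equation*}
\widehat g_m(0)=\frac{2\eta_m}3,\qquad
\widehat g_m(n)=\frac{4\eta_m}{v^2}\Big(1-\frac{\sin v}{v}\Big),\quad
v=2\pi\eta_mn\neq0 .
\end{equation*}
Hence $\inf_n(1+n^2)\widehat g_m(n)>0$. The coefficients of $\psi_m$ are real
and $O(n^{-2})$. So there is $\gamma_m\in(0,1/2]$ such that
\begin{equation}
\chi_m=g_m+\gamma_m\psi_m \label{chi}
\end{equation}
has non-negative Fourier coefficients. Their sum is $\chi_m(0)=1$. Thus
$\chi_m$ is the characteristic function of a probability law $\nu_m$ on $\Z$.

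Let $m(1),m(2),\dots$ be the non-decreasing sequence in which each $m\geq1$
occurs $\lceil\gamma_m^{-2}\rceil$ times. Approximate $\nu_{m(k)}$, within
$2^{-k}$ in $\ell_1$, by a finitely supported law with rational weights.
Translate this law into the non-negative integers, and represent it by a list.
Translation does not change the modulus of a characteristic function, so
\begin{equation*}
\sup_{\T}|c_k-\chi_{m(k)}^2|\leq2^{1-k}.
\end{equation*}
It is therefore enough to check the conditions for $\chi_{m(k)}^2$.

On $K_m$ we have $\sum_{k:\,m(k)=m}\chi_{m(k)}^2\geq1$. Since the sets $K_m$
increase, the series diverges on their union. Next, $\chi_m$ vanishes outside
$O_m'=O_m\cup(-\eta_m,\eta_m)$, and $|E\cap O_m'|\leq2^{1-m}$. By the
Borel--Cantelli lemma, almost every point of $E$ lies in finitely many sets
$O_m'$. This gives \textbf{A1}. A compact subset of $E^\circ\setminus\{0\}$ is
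at positive distance from $(\T\setminus E)\cup\{0\}$, so it meets finitely many
sets $O_m'$. This gives \textbf{A2}. Finally, if $\lambda\neq0$, then
$g_m(\lambda)=0$ and $\chi_m(\lambda)\leq1/2$ for large $m$, which gives
\textbf{A3}.
\end{proof}

\begin{remark}
By (\ref{chi}),
$\nu_m(n)=\widehat g_m(n)+\gamma_m\int_{\T}\psi_m(\varkappa)\cos(2\pi\varkappa
n)\,d\varkappa$. The law is a positive envelope plus oscillations at prescribed
frequencies, and in this sense it is cyclical.
\end{remark}

\section{Towers with hidden periodicities}

The automorphism is built by cutting and stacking. It depends on the
displacement laws and on integers $N_1,N_2,\dots$, which always satisfy the
following condition.

\medskip

\textbf{B1.} $N_k\geq2^kt_{k+1}$ for all $k\geq1$.

\medskip

At stage $k$ there are $r_k$ columns, numbered $0,\dots,r_k-1$. Each consists
of $h_k$ levels, numbered $0,\dots,h_k-1$. The levels are disjoint intervals of
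length $w_k$, and $T$ translates each level, except the top one, onto the next.
We start with $r_1=h_1=w_1=1$, and set
\begin{equation}
H_k=h_k+t_k,\quad p_k=r_kH_k,\quad h_{k+1}=N_kp_k,\quad
r_{k+1}=d_k^{\,r_kN_k},\quad w_{k+1}=\frac{w_k}{N_kr_{k+1}} . \label{par}
\end{equation}

To pass to stage $k+1$, cut each column into $N_kr_{k+1}$ subcolumns of width
$w_{k+1}$. Form one new column for each word
\begin{equation*}
s=(s_0,\dots,s_{r_kN_k-1})\in\{1,\dots,d_k\}^{r_kN_k}.
\end{equation*}
This column is divided into $r_kN_k$ slots of height $H_k$. Slot $j$ receives a
subcolumn of the old column $j\bmod r_k$, with its bottom at height
\begin{equation}
jH_k+a_k(s_j). \label{pos}
\end{equation}
The remaining $t_k$ levels of the slot are new intervals (spacers). Each new
column uses $N_k$ subcolumns of each old column, so every subcolumn is used
once. The new columns are numbered lexicographically. Thus the old columns
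recur with period $p_k$, and the period is hidden by independent displacements.

Let $\Omega_k$ be the union of the levels of stage $k$, and let $\mu$ be
Lebesgue measure on $\Omega=\bigcup_k\Omega_k$. Then
$\mu(\Omega_{k+1})=(1+t_k/h_k)\mu(\Omega_k)$, so $\mu(\Omega)<\infty$ by
\textbf{B1}. The top levels of stage $k+1$, and likewise the bottom levels,
have total measure
\begin{equation}
r_{k+1}w_{k+1}=w_k/N_k\longrightarrow0 . \label{top}
\end{equation}
Hence $T$ is an automorphism of $(\Omega,\mu)$. We leave $\mu$ unnormalized,
since normalization does not change the unitary class of $U$.

Let $V_k$ be the space of functions which are constant on each level of stage
$k$ and vanish outside $\Omega_k$. These spaces increase, and their union is
dense in $L_2(\Omega,\mu)$. Let $F$ be a column vector with entries in $V_k$.
Its matrix-valued spectral measure $\Sigma_F$ is defined by
\begin{equation*}
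\int_{\T}e(n\lambda)\,\Sigma_F(d\lambda)=\int_\Omega(U^nF)F^*\,d\mu,\quad
n\in\Z .
\end{equation*}
For a single function $f$ this is $\sigma_f$. With $F(i,n)$ denoting the value
of $F$ on level $n$ of column $i$, put
\begin{equation*}
P_{k,i}(\lambda)=\sqrt{w_k}\sum_{n=0}^{h_k-1}F(i,n)e(n\lambda),\qquad
Q_k(\lambda)=\sum_{i=0}^{r_k-1}e(iH_k\lambda)P_{k,i}(\lambda).
\end{equation*}
The periodogram of $F$ at stage $k$, and the Fej\'er kernel, are
\begin{equation*}
I_k^F=\sum_{i=0}^{r_k-1}P_{k,i}P_{k,i}^*,\qquad
\Phi_N(\lambda)=\frac1N\Big|\sum_{j=0}^{N-1}e(j\lambda)\Big|^2 .
\end{equation*}
By Parseval's identity, $\int_{\T}\tr I_k^F\,d\lambda=\|F\|^2$, where
$\|\cdot\|$ is the $L_2(\mu)$ norm. Note that $p_k$, $Q_k$ and $I_k^F$ do not
depend on $N_k,N_{k+1},\dots$

\begin{lemma}
\label{lemrec} If the entries of $F$ lie in $V_k$, then
\begin{equation}
I_{k+1}^F=(1-c_k)I_k^F+R_k^F,\qquad
R_k^F(\lambda)=c_k(\lambda)\Phi_{N_k}(p_k\lambda)Q_k(\lambda)Q_k(\lambda)^*,
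\label{rec}
\end{equation}
and
\begin{equation}
\int_{\T}\Phi_{N_k}(p_k\lambda)|Q_k(\lambda)|^2d\lambda=\|F\|^2 . \label{mass}
\end{equation}
\end{lemma}

\begin{proof}
Put $Y_j=e(jH_k\lambda)P_{k,\,j\bmod r_k}(\lambda)$ for $0\leq j<r_kN_k$. By
(\ref{par}) and (\ref{pos}),
\begin{equation*}
P_{k+1,s}(\lambda)=(N_kr_{k+1})^{-1/2}\sum_je(a_k(s_j)\lambda)Y_j .
\end{equation*}
The average of $e((a_k(s_j)-a_k(s_{j'}))\lambda)$ over the $r_{k+1}$ words $s$
is $1$ if $j=j'$, and $c_k(\lambda)$ otherwise. Therefore
\begin{equation*}
I_{k+1}^F=\frac{1-c_k}{N_k}\sum_jY_jY_j^*
+\frac{c_k}{N_k}\Big(\sum_jY_j\Big)\Big(\sum_jY_j\Big)^* .
\end{equation*}
Here $\sum_jY_jY_j^*=N_kI_k^F$ and
$\sum_jY_j=Q_k(\lambda)\sum_{u=0}^{N_k-1}e(up_k\lambda)$, which proves
(\ref{rec}). The trigonometric polynomials $Y_j$ have disjoint sets of
frequencies. Hence $\int_{\T}|\sum_jY_j|^2d\lambda=N_k\|F\|^2$, which is
(\ref{mass}).
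\end{proof}

In (\ref{rec}), the term $R_k^F$ is the spectrum of a regression function of
period $p_k$, namely the mean of $F$ over the displacements. The other term is
the spectrum of the noise. As $N_k\to\infty$, the regression term becomes
atomic, and we are led to the measure
\begin{equation}
\Sigma_{F,k}=(1-c_k)I_k^F\,d\lambda
+\frac1{p_k}\sum_{j=0}^{p_k-1}(c_kQ_kQ_k^*)(j/p_k)\,\delta_{j/p_k}. \label{lim}
\end{equation}

\begin{lemma}
\label{lemweak} Let the entries of $F$ lie in $V_k$.

(i) The measures $I_l^F\,d\lambda$ converge weakly to $\Sigma_F$ as
$l\to\infty$.

(ii) Let $N_1,\dots,N_{k-1}$ be fixed. For every weak neighbourhood of
$\Sigma_{F,k}$ there is $N$ such that $\Sigma_F$ lies in this neighbourhood
whenever $N_k\geq N$, for all choices of $N_{k+1},N_{k+2},\dots$ satisfying
\textbf{B1}.
\end{lemma}

\begin{proof}
For $l\geq k$, the matrix $\int_{\T}e(n\lambda)I_l^F\,d\lambda$ is the integral
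of $(U^nF)F^*$ over those levels of stage $l$ whose height $n'$ satisfies
$0\leq n'-n<h_l$. The other levels have total measure at most $|n|r_lw_l$, and
$F$ vanishes outside $\Omega_l$. Hence, entry by entry,
\begin{equation}
\Big|\int_{\T}e(n\lambda)\,\Sigma_F(d\lambda)
-\int_{\T}e(n\lambda)I_l^F\,d\lambda\Big|\leq|n|\,r_lw_l\sup|F|^2 . \label{err}
\end{equation}
All the measures involved are non-negative definite, with total trace
$\|F\|^2$. On this set the weak topology is that of convergence of Fourier
coefficients. So (i) follows from (\ref{top}) and (\ref{err}).

For (ii), take $l=k+1$. The right-hand side of (\ref{err}) is then
$|n|w_kN_k^{-1}\sup|F|^2$, whatever the later parameters are. Also,
$\Phi_N(p_k\lambda)\,d\lambda$ converges weakly to
$p_k^{-1}\sum_j\delta_{j/p_k}$ as $N\to\infty$. By (\ref{rec}),
$I_{k+1}^F\,d\lambda$ therefore converges weakly to $\Sigma_{F,k}$ as
$N_k\to\infty$.
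\end{proof}

\section{Weak mixing}

We first show that none of the hidden periods produces an eigenvalue.

\begin{theorem}
\label{thwm} Under \textbf{A3} and \textbf{B1}, the automorphism $T$ is ergodic
and weakly mixing.
\end{theorem}

\begin{proof}
Let $U\varphi=e(\lambda)\varphi$, so that
$\varphi(T^ny)=e(-n\lambda)\varphi(y)$. The set $\Omega_{k+1}$ is the disjoint
union of the orbit segments $\{T^ny:0\leq n<h_{k+1}\}$, where $y$ runs over the
bottom levels. Let $\Pi_k$ replace a function, on each segment, by its
least-squares fit by a multiple of $e(-n\lambda)$, and by zero outside
$\Omega_{k+1}$. This is an orthogonal projection, and
$\Pi_k\varphi=\varphi\mathbf{1}_{\Omega_{k+1}}$. Choose $f_k\in V_k$ with
$f_k\to\varphi$ in $L_2$. Then $\Pi_kf_k\to\varphi$.

Let $\lambda=0$. Every segment visits each level of stage $k$ exactly $N_k$
times. So $\Pi_kf_k$ is constant on $\Omega_{k+1}$, and $\varphi$ is constant.

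Let $\lambda\neq0$. For $F=f_k$, the Cauchy--Schwarz inequality gives
$I_k^F\leq h_k\|f_k\|^2$ and $|Q_k|^2\leq p_k\|f_k\|^2$. Since
$\Phi_{N_k}\leq N_k$, formula (\ref{rec}) yields
\begin{equation*}
\|\Pi_kf_k\|^2=\frac{I_{k+1}^{f_k}(\lambda)}{h_{k+1}}
\leq\Big(\frac1{N_k}+c_k(\lambda)\Big)\|f_k\|^2 .
\end{equation*}
By \textbf{A3}, $\|\varphi\|^2\leq\|\varphi\|^2/4$. Hence $\varphi=0$.
\end{proof}

\section{Lebesgue decomposition and multiplicity}

Weak convergence alone determines neither the a.c.\ part of a measure nor the
multiplicity. We control both by upper semicontinuous functionals. For a
non-negative definite $2\times2$ matrix-valued measure $\Sigma$ on $\T$, put
\begin{equation*}
\Delta(\Sigma)=\int_{\T}\Big(\det\frac{d\Sigma}{d\rho}\Big)^{1/2}d\rho ,
\end{equation*}
where $\rho$ is any finite measure dominating $\Sigma$. By homogeneity, the
value does not depend on $\rho$, and $\Delta$ is additive on mutually singular
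measures. A prime will denote the density of the a.c.\ part of a measure. For a
scalar measure $\sigma$, put
\begin{equation*}
\Delta_0(\sigma)=\Delta\big(\mathrm{diag}(\sigma,d\lambda)\big)
=\int_{\T}\sqrt{\sigma'}\,d\lambda .
\end{equation*}

\begin{lemma}
\label{lemusc} The functionals $\Delta$ and $\Delta_0$ are upper semicontinuous
in the weak topology.
\end{lemma}

This is an instance of the semicontinuity principle of Goffman and Serrin
(1964). A direct proof is included in the Appendix.

Fix a closed set $K\subset\T$, possibly empty, which contains no rational
point. Thus $K$ does not overlap the atoms of any of the measures (\ref{lim}).
Let $\mathcal{L}_k$ be the finite set of indicators of the levels of stages
$1,\dots,k$, and let $\mathcal{L}=\bigcup_k\mathcal{L}_k$. The next two
conditions are required for all $k\geq1$, all $f\in\mathcal{L}_k$, and all
two-dimensional vectors $F$ with entries in $\mathcal{L}_k$.

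\medskip

\textbf{B2.} The regression terms satisfy
\begin{equation*}
\int_{\T}\big(R_k^f\big)^{1/2}d\lambda\leq2^{-k},\qquad
\int_{\T}\big(\tr I_k^F\,\tr R_k^F\big)^{1/2}d\lambda\leq2^{-k},\qquad
R_k^f\leq2^{-k}\ \text{ on }K.
\end{equation*}

\textbf{B3.} The spectral measures of $T$ satisfy
\begin{align}
\Delta_0(\sigma_f)&\leq\int_{\T}\big(I_k^f\big)^{1/2}d\lambda+2^{-k},
\label{b31}\\
\Delta(\Sigma_F)&\leq\int_{\T}\big(\det I_k^F\big)^{1/2}d\lambda+2^{-k},
\label{b32}\\
\sigma_f(K)&\leq\int_KI_k^f\,d\lambda+2^{-k}. \label{b33}
\end{align}

\begin{lemma}
\label{lemchoice} The integers $N_k$ can be chosen so that
\textbf{B1}--\textbf{B3} hold.
\end{lemma}

\begin{proof}
Suppose that $N_1,\dots,N_{k-1}$ have been chosen. Then $\mathcal{L}_k$ and
$p_k$ are fixed, and so are the finitely many bounded functions $Q_k$, $I_k^f$,
$I_k^F$ involved. We have
\begin{equation*}
\int_{\T}\Phi_N(p_k\lambda)^{1/2}d\lambda=O(N^{-1/2}\log N),\qquad
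\Phi_N(p_k\lambda)\leq\frac1{N\sin^2(\pi p_k\lambda)} .
\end{equation*}
The function $\sin^2(\pi p_k\lambda)$ is bounded away from zero on $K$. Hence
the inequalities of \textbf{B2} with index $k$ hold for large $N_k$.

The atomic part of (\ref{lim}) is singular, has rank at most one at each atom,
and gives no mass to $K$. So it contributes nothing to the three functionals in
\textbf{B3}. Since $1-c_k\leq1$, their values at the measure (\ref{lim}) do not
exceed the integrals in (\ref{b31})--(\ref{b33}). The three functionals are
upper semicontinuous, by Lemma \ref{lemusc} and because $K$ is closed. By Lemma
\ref{lemweak}(ii), if $N_k$ is large, then (\ref{b31})--(\ref{b33}) hold for
every continuation of the construction satisfying \textbf{B1}. We choose such
an $N_k\geq2^kt_{k+1}$ and proceed by induction.
\end{proof}

Put
\begin{equation*}
\pi_k(\lambda)=\prod_{j\geq k}(1-c_j(\lambda)).
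\end{equation*}
Under \textbf{A1}, for almost every $\lambda\notin E$ all the $\pi_k(\lambda)$
vanish. For almost every $\lambda\in E$ we have $\pi_k(\lambda)>0$ for all
large $k$.

\begin{lemma}
\label{lemae} Assume \textbf{B1} and \textbf{B2}, and let the entries of $F$
lie in $\mathcal{L}_n$. Then, almost everywhere,
\begin{equation}
\lim_{l\to\infty}I_l^F=I_\infty^F:=\pi_nI_n^F+\sum_{k\geq n}\pi_{k+1}R_k^F,
\qquad\text{and}\qquad\Sigma_F'\geq I_\infty^F . \label{ae}
\end{equation}
\end{lemma}

\begin{proof}
Iteration of (\ref{rec}) gives
\begin{equation}
I_l^F=I_n^F\prod_{j=n}^{l-1}(1-c_j)
+\sum_{k=n}^{l-1}R_k^F\prod_{j=k+1}^{l-1}(1-c_j). \label{iter}
\end{equation}
By \textbf{B2}, for each entry $f$ of $F$ the series $\sum_k(R_k^f)^{1/2}$
converges almost everywhere. Hence so does $\sum_k\tr R_k^F$, and we can pass
to the limit in (\ref{iter}) term by term.

For a continuous function $\phi\geq0$ and a constant vector $z$, Lemma
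\ref{lemweak}(i) and Fatou's lemma give
\begin{equation*}
\int_{\T}\phi\,d(z^*\Sigma_Fz)=\lim_l\int_{\T}\phi\,z^*I_l^Fz\,d\lambda
\geq\int_{\T}\phi\,z^*I_\infty^Fz\,d\lambda .
\end{equation*}
So the measure $\Sigma_F-I_\infty^F\,d\lambda$ is non-negative definite, and
therefore so is its a.c.\ part.
\end{proof}

We use the following form of the spectral theorem (see Nadkarni, 1998). Let the
functions $f_i$ span a dense subspace, and let $\rho$ dominate their spectral
measures. Then the multiplicity at $\rho$-almost every $\lambda$ is the rank of
the Gram matrix formed by the $\rho$-densities of their cross-spectral
measures. This applies separately to the a.c.\ and the singular part of $U$,
with the family $\mathcal{L}$.

\begin{theorem}
\label{thac} Under \textbf{A1} and \textbf{B1}--\textbf{B3}, the a.c.\ part of
$U$ is unitarily equivalent to $M_E\oplus M_E\oplus\cdots$.
\end{theorem}

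\begin{proof}
Let $f\in\mathcal{L}_n$. By (\ref{iter}),
\begin{equation*}
\big(I_l^f\big)^{1/2}\leq\big(I_n^f\big)^{1/2}
+\sum_{k\geq n}\big(R_k^f\big)^{1/2},
\end{equation*}
and the right-hand side is integrable by \textbf{B2}. Dominated convergence in
(\ref{b31}) gives
\begin{equation*}
\int_{\T}(\sigma_f')^{1/2}d\lambda\leq\int_{\T}(I_\infty^f)^{1/2}d\lambda .
\end{equation*}
Together with (\ref{ae}), this shows that $\sigma_f'=I_\infty^f$ almost
everywhere. By \textbf{A1}, $I_\infty^f=0$ almost everywhere outside $E$. Since
$\mathcal{L}$ spans a dense subspace, the a.c.\ part of $U$ is carried by $E$.

Now let $b_0,\dots,b_{r_n-1}$ be the indicators of the bottom levels of stage
$n$, and let $f=\sum_iz_ib_i$ with $z\in\C^{r_n}$. Then $I_n^f=w_n|z|^2$. By
(\ref{rec}), $I_l^f\geq\pi_nw_n|z|^2$ for all $l\geq n$, and Lemma
\ref{lemweak}(i) gives $\sigma_f'\geq\pi_nw_n|z|^2$ almost everywhere. Let $z$
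run over a countable dense set. We see that the matrix of a.c.\ densities of
$b_0,\dots,b_{r_n-1}$ has rank $r_n$ almost everywhere on $\{\pi_n>0\}$. Almost
every point of $E$ belongs to this set for all large $n$, and $r_n\to\infty$.
So the multiplicity is infinite almost everywhere on $E$.
\end{proof}

\begin{theorem}
\label{thsing} Under \textbf{A2} and \textbf{B1}--\textbf{B3}, the singular
part of $U$ has simple spectrum, and its spectral type gives no mass to
$K\cup(E^\circ\setminus\{0\})$.
\end{theorem}

\begin{proof}
Let $F$ be a two-dimensional vector with entries in $\mathcal{L}_n$. If $A$ and
$R$ are non-negative definite $2\times2$ matrices and $\det R=0$, then
\begin{equation*}
\det(A+R)=\det A+\tr(\mathrm{adj}(A)R)\leq\det A+\tr A\,\tr R .
\end{equation*}
Applying this to (\ref{rec}), we get
\begin{equation*}
\big(\det I_{k+1}^F\big)^{1/2}\leq\big(\det I_k^F\big)^{1/2}
+\big(\tr I_k^F\,\tr R_k^F\big)^{1/2},\quad k\geq n .
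\end{equation*}
By \textbf{B2}, the functions $(\det I_k^F)^{1/2}$ therefore have an integrable
majorant. Let $\Sigma_F^s$ be the singular part of $\Sigma_F$. From
(\ref{b32}), (\ref{ae}) and the monotonicity of the determinant on non-negative
definite matrices,
\begin{equation*}
\Delta(\Sigma_F^s)+\int_{\T}(\det\Sigma_F')^{1/2}d\lambda=\Delta(\Sigma_F)
\leq\int_{\T}(\det I_\infty^F)^{1/2}d\lambda
\leq\int_{\T}(\det\Sigma_F')^{1/2}d\lambda .
\end{equation*}
Hence $\Delta(\Sigma_F^s)=0$. So, in the singular part of $U$, all the
principal $2\times2$ minors of the Gram matrix of $\mathcal{L}$ vanish almost
everywhere with respect to the singular spectral type. A Gram matrix with this
property has rank at most one, which proves the first assertion.

Let $f\in\mathcal{L}_n$. By (\ref{iter}),
\begin{equation*}
I_l^f\leq G:=I_n^f+\sum_{k\geq n}R_k^f,\quad l\geq n .
\end{equation*}
By \textbf{B2}, the function $G$ is bounded on $K$. Passing to the limit in
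(\ref{b33}) and using (\ref{ae}), we obtain
\begin{equation*}
\sigma_f(K)\leq\int_KI_\infty^f\,d\lambda\leq\int_K\sigma_f'\,d\lambda .
\end{equation*}
Thus $\sigma_f$ has no singular mass on $K$.

Finally, let $C\subset E^\circ\setminus\{0\}$ be compact. By (\ref{mass}),
$\int_CR_k^f\,d\lambda\leq\|f\|^2\sup_Cc_k$. So $G$ is integrable on $C$, by
\textbf{A2}. For continuous $\phi$ supported in $C$, Lemma \ref{lemweak}(i) and
dominated convergence give
$\int\phi\,d\sigma_f=\int\phi I_\infty^f\,d\lambda$. Hence $\sigma_f$ is a.c.\
on the open set $E^\circ\setminus\{0\}$. Since $\mathcal{L}$ spans a dense
subspace, the second assertion follows.
\end{proof}

\section{Spectral types of ergodic automorphisms}

We can now state the main result.

\begin{theorem}
\label{thmain} Let $E\subset\T$ be a symmetric Borel set, and let $K\subset\T$
be a closed set without rational points. There is a weakly mixing automorphism
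of a non-atomic standard probability space whose Koopman operator on $L_2^0$
has the form (\ref{main}), where $\tau$ is a finite continuous singular
measure, possibly zero, with $\tau(E^\circ\cup K)=0$.
\end{theorem}

\begin{proof}
Choose the displacement laws by Lemma \ref{lemlaws} and the integers $N_k$ by
Lemma \ref{lemchoice}. Theorems \ref{thac} and \ref{thsing} give (\ref{main}),
with $\tau$ vanishing on $K\cup(E^\circ\setminus\{0\})$. By Theorem \ref{thwm},
$U$ has no eigenvector in $L_2^0$. So $\tau$ has no atom, at $0$ or elsewhere.
\end{proof}

\begin{remark}
Maximal spectral types are symmetric. Hence Theorem \ref{thmain} describes
their a.c.\ parts completely: the class of an a.c.\ measure is the a.c.\ part
of the maximal spectral type of an ergodic automorphism if and only if it is
symmetric.
\end{remark}

The answer to \textbf{Q1} is as follows.

\begin{theorem}
\label{thq1} Let $E$ be a symmetric Borel set whose interior contains all the
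rational points of $\T$. There is a mixing automorphism with maximal spectral
type $\mathbf{1}_E\,d\lambda$ and infinite multiplicity. In particular, for
every $\varepsilon>0$ there is a mixing automorphism whose maximal spectral
type is a.c.\ and is carried by a set of Lebesgue measure less than
$\varepsilon$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thmain} with $K=\T\setminus E^\circ$. Then $\tau=0$. Mixing
follows from (\ref{spec}) and the Riemann--Lebesgue lemma. For the last
assertion, cover the rational points by open arcs of total length less than
$\varepsilon/2$, and let $E$ be the union of these arcs and their reflections.
\end{proof}

The answer to \textbf{Q2} is obtained when $E$ is an arc.

\begin{theorem}
\label{thq2} Let $0<\delta<1/2$. There is a weakly mixing automorphism whose
spectrum is Lebesgue of infinite multiplicity on $(-\delta,\delta)$, and simple
and singular on the complementary arc. In its spectral sequence, every
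$\sigma_j$ with $j\geq2$ has topological support $[-\delta,\delta]$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thmain} with $E=(-\delta,\delta)$ and $K=\emptyset$. The
spectral sequence of (\ref{main}) is $\sigma_1=\tau+\mathbf{1}_E\,d\lambda$ and
$\sigma_j=\mathbf{1}_E\,d\lambda$ for $j\geq2$, with $\tau(E)=0$.
\end{proof}

\section{Remarks on some consequences}

In this section $T$ is the automorphism of Theorem \ref{thq1}, with $|E|<1$.

\begin{remark}
Kolmogorov's group property is the relation $\sigma_1*\sigma_1\ll\sigma_1$.
Katok and Stepin (1967) showed that it can fail, and Ryzhikov (2024) treats the
question for mixing automorphisms. Our example shows that it can fail with
purely a.c.\ spectrum. Indeed, $E^\circ$ is open and dense, so
$\mathbf{1}_E*\mathbf{1}_E$ is positive everywhere.
\end{remark}

\begin{remark}
Positive entropy forces a Lebesgue component (Rokhlin and Sinai, 1961), so $T$
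has zero entropy. By Krieger (1970), it has a generating partition into two
sets. This gives a mixing stationary sequence $\xi$ of zeros and ones with the
following property: every centred, square integrable noise
\begin{equation*}
\varepsilon(t)=G\big((\xi(t+j))_{j\in\Z}\big),\quad t\in\Z,
\end{equation*}
has a spectral density, and this density vanishes outside $E$. By the
Fej\'er--Lebesgue theorem, for each $G$ and almost every $\lambda\notin E$,
\begin{equation*}
\frac1n\,\mathbb{E}\Big|\sum_{t=0}^{n-1}\varepsilon(t)e(t\lambda)\Big|^2
\longrightarrow0,\quad n\to\infty .
\end{equation*}
So the least-squares estimate of the amplitude of a harmonic with such a known
frequency has error $o_P(n^{-1/2})$. For a Gaussian sequence $\xi$ with a
spectral density, no set of frequencies of positive measure has this property
for all $G$.
\end{remark}

\section{Final Comments}

Symmetry is the only restriction on the a.c.\ part of a maximal spectral type.
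For purely a.c.\ types our result is a sufficient condition rather than a
characterization. Every symmetric Borel set becomes the carrier of such a type
after adding a set of arbitrarily small measure. On the other hand, a carrier
must meet every arc in positive measure, and we do not know whether every
symmetric set with this property occurs. The rational points enter only as the
atoms in (\ref{lim}), so other carriers may call for regression functions that
are not periodic. Flows and actions of other Abelian groups have not been
considered here.

\section*{Appendix}

\noindent\textbf{Proof of Lemma \ref{lemusc}.} It is enough to treat $\Delta$.
We show that
\begin{equation}
\Delta(\Sigma)=\inf_B\frac12\int_{\T}\tr\big(B(\lambda)\,\Sigma(d\lambda)\big),
\label{var}
\end{equation}
where $B$ runs over the continuous functions whose values are positive definite
Hermitian $2\times2$ matrices of determinant one. The lemma follows, since an
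infimum of weakly continuous functionals is upper semicontinuous.

Let $\rho=\tr\Sigma$ and $A=d\Sigma/d\rho$, so that $A\geq0$ and $\tr A=1$. The
inequality between the arithmetic and geometric means, applied to the
eigenvalues of $B^{1/2}AB^{1/2}$, gives $\frac12\tr(BA)\geq(\det A)^{1/2}$. So
the infimum is at least $\Delta(\Sigma)$.

Conversely, choose uniformly bounded continuous matrix functions $C_j$ which
converge to $A^{1/2}$ $\rho$-almost everywhere. For $\epsilon>0$, put
\begin{equation*}
A_j=C_jC_j^*+\epsilon\,\mathrm{Id},\qquad B_j=(\det A_j)^{1/2}A_j^{-1}.
\end{equation*}
The functions $B_j$ are admissible in (\ref{var}) and uniformly bounded. They
converge $\rho$-almost everywhere to
$B_\infty=(\det A_\epsilon)^{1/2}A_\epsilon^{-1}$, where
$A_\epsilon=A+\epsilon\,\mathrm{Id}$. Moreover,
\begin{equation*}
\tfrac12\tr(B_\infty A)\leq\tfrac12\tr(B_\infty A_\epsilon)
=(\det A_\epsilon)^{1/2}.
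\end{equation*}
By bounded convergence, the infimum is at most
$\int_{\T}(\det A_\epsilon)^{1/2}d\rho$. Letting $\epsilon\to0$ proves
(\ref{var}).\hfill$\square$

\end{document}
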